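# Invariant circles of the Lagarias–Rains maps: an exact criterion and its consequences

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For real $a,b$ let
$$T(x,y)=(F(x)-y,\;x),\qquad F(x)=ax\ \ (x\ge0),\qquad F(x)=bx\ \ (x\le 0).$$
Put $\mu=(a-b)/2$ and $\nu=(a+b)/2$. The map $T$ induces a homeomorphism $f$ of the circle of rays, with rotation number $\alpha\in[0,1/2]$. Let $c_\pm$ be the rays through $(0,\pm1)$. Call the parameter *critical* if $f^kc_+=c_-$ for some $k\in\mathbb Z$. An *invariant circle* is a $T$-invariant Jordan curve in $\mathbb R^2\setminus\{0\}$.

Let $\Omega_P\subset\Omega_B\subset\Omega_{SB}$ be the sets of parameters for which, respectively, $T$ has finite order, all orbits are bounded, and some nonzero orbit is bounded. Let $\Sigma_\mu=\{\nu:(\mu,\nu)\in\Omega_{SB}\}$.

### Previous results

For $a\ne b$ and irrational $\alpha$, two sufficient conditions for an invariant circle were known.

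* **Herman** [H86, VIII.5.1]: $\alpha$ has bounded partial quotients.
* **Lagarias and Rains** [LR2, Theorems 2.2 and 3.4]: the parameter is critical. The circle then consists of finitely many conic arcs, each on a level curve of a quadratic form.

Roberts, Saito and Vivaldi [RSV] later studied the curves of critical parameters; their introduction lists these same two existence results. General linearization theorems such as [KT] and [LW] do not apply, because $f$ is not $C^2$. Even for $C^2$ maps, bounded type cannot be relaxed in general [HS].

To my knowledge, the following problems were open.

1. Can $\alpha$ be irrational with no invariant circle [LR2, §5]? Such a map has a dense orbit in $\mathbb R^2$, by [H86, VIII.2.4]. Herman conjectured that dense orbits occur in the Froeschlé group, which contains these maps [H86, p. 221].
2. Does every $\Sigma_\mu$ have positive measure [LR3, Conjecture B]?
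3. Is $\Sigma_\mu$ a Cantor set for every $\mu\neq0$? In [LR3] this is proved outside a set of algebraic $\mu$.
4. Are the finite-order parameters, together with the critical ones having irrational $\alpha$, dense in $\Omega_{SB}$ [LR2, Conjecture A]? Is $\Omega_P$ dense in $\Omega_B$, as conjectured in [BBR]?

### New results

The main theorem replaces the Lagarias–Rains hypothesis by a necessary and sufficient one. The orbit of $c_+$ need not hit $c_-$, but it must approach $c_-$ fast enough.

**Theorem 1.** *Let $a\ne b$, and let $\alpha$ be irrational with convergents $p_n/q_n$. Using angular distance, put*
$$\delta_n=\min_{|k|\le q_n/2}\operatorname{dist}(f^kc_+,c_-).$$
*Then $T$ has an invariant circle if and only if*
$$\sum_n\frac{q_{n+1}}{q_n}\,\delta_n<\infty. \tag{1}$$
*In that case the invariant circle through $(0,1)$ is the uniform limit of the piecewise conic curves $|\det(v,T^{q_n}v)|=\mathrm{const}$ through $(0,1)$.*

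At critical parameters $\delta_n$ is eventually zero. In general it decays at least exponentially, so (1) contains Herman's condition too. The next theorem is a strong converse to the theorem of Lagarias and Rains.

**Theorem 2.** *Let $a\neq b$, let $\alpha$ be irrational, and suppose the parameter is not critical. Then the radial function of any invariant circle is differentiable almost nowhere. In particular, no arc of the circle is rectifiable.*

The irrationality exponent of $\alpha$ is $1+\limsup\,(\log q_{n+1}/\log q_n)$.

**Theorem 3.**

*(a) If $\alpha$ is irrational with exponent less than $3$, then $T$ has an invariant circle.*

*(b) For every $\mu\ne0$ there is a dense set of $\nu\in\Sigma_\mu$ for which $\alpha$ has exponent exactly $3$ and $T$ has no invariant circle.*

**Theorem 4.** *Let $\mu\neq0$.*

*(a) $\Sigma_\mu$ is a Cantor set of positive Lebesgue measure.*

*(b) For almost every $\nu\in\Sigma_\mu$, the map $T$ has an invariant circle with no rectifiable arc.*

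*(c) For a residual set of $\nu\in\Sigma_\mu$, the number $\alpha$ is irrational and there is no invariant circle. Hence $T$ has a dense orbit.*

**Theorem 5.** *$\Omega_P$ is dense in $\Omega_{SB}$.*

Since $\Sigma_0=[-2,2]$, all four problems have affirmative answers. By Fubini's theorem, $\Omega_B$ has positive area and has full measure in $\Omega_{SB}$.

## 2. Preliminaries

When $a=b$ the map is linear, and Theorems 3(a) and 5 are immediate there. From now on $a\ne b$. Constants $C,c>0$, and those implied by $O$ and $\asymp$, depend only on $(a,b)$ unless stated otherwise.

Write $[u,w]=\det(u,w)$ and $e_\theta=(\cos\theta,\sin\theta)$, and let $|J|$ be the length of an arc $J$. Area preservation gives
$$Df^j(\theta)=|T^je_\theta|^{-2}.$$
Thus $f$ is a $C^1$ diffeomorphism, and $\log Df$ is Lipschitz and piecewise smooth, with corners exactly at $c_\pm$. In particular we have *bounded distortion*: if $J,\dots,f^{k-1}J$ have disjoint interiors, then $Df^k$ varies on $J$ by a bounded factor.

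Let $R(x,y)=(y,x)$ and $\sigma(x,y)=(x,F(x)-y)$. These are involutions, with $T=R\sigma$ and $\sigma T\sigma=T^{-1}$. On rays, $\sigma$ is an orientation-reversing $C^1$ diffeomorphism exchanging $c_+$ and $c_-$. Conjugation by $-I$ exchanges $a$ with $b$ and $c_+$ with $c_-$. Together these symmetries let us assume $k>0$ when $f^kc_+$ is near $c_-$, since $\sigma f^kc_+=f^{-k}c_-$.

**Denjoy theory** (see [H79]). Suppose $\alpha$ is irrational. Then $f$ is conjugate to a rotation. It has a unique invariant probability measure $m$, which $\sigma$ therefore preserves. With $\|\cdot\|$ the distance to $\mathbb Z$, put
$$\Delta_n=\|q_n\alpha\|\asymp1/q_{n+1},\qquad r_n=q_{n+1}/q_n.$$
Let $I_n(\theta)$ be the arc of measure $\Delta_n$ between $\theta$ and $f^{q_n}\theta$. The index $n$ is always taken large. We use four standard facts.

* **(D0)** Any $q_{n+1}$ consecutive iterates of $I_n(\theta)$ have disjoint interiors. Any $q_{n+1}$ consecutive points of an orbit leave gaps of measure at most $\Delta_n+\Delta_{n+1}$.
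* **(D1)** $Df^{q_n}\asymp1$, that is, $|T^{q_n}v|\asymp|v|$.
* **(D2)** If an arc from $\theta$ to $\theta'$ has measure at most $2\Delta_n$, then its length is $O(|I_n(\theta)|)$, and $|I_n(\theta')|\asymp|I_n(\theta)|$.
* **(D3)** There is $\lambda<1$ with $|I_n(\theta)|\le C\lambda^{n-j}|I_j(\theta)|$ for $j\le n$.

Here (D1) is Denjoy's inequality, and (D2) follows from it. So does (D3), because $I_n(\theta)$ contains both $I_{n+2}(\theta)$ and $f^{q_{n+2}}I_{n+2}(\theta)$, while $I_{n+1}(\theta)\subset f^{-q_n}I_n(\theta)$. The constants depend only on the variation of $\log Df$.

**Invariant circles.** Still assume $\alpha$ irrational. The Gottschalk–Hedlund theorem [GH] says that, over a minimal homeomorphism of a compact space, a continuous function with bounded Birkhoff sums along one orbit is a continuous coboundary. Apply it to $\log|Te_\theta|$. An invariant circle exists exactly when there is a continuous $\rho>0$ with
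$$\rho(f\theta)=\rho(\theta)\,|Te_\theta|. \tag{2}$$
The invariant circles are then the dilates of $\{\rho(\theta)e_\theta\}$.

Normalize $\int\rho^2d\theta=1$. By (2), $dm=\rho^2d\theta$, so measure and length are comparable. Moreover $h(\theta)=\int_{\pi/2}^\theta\rho^2$ is a $C^1$ conjugacy from $f$ to $s\mapsto s+\alpha$, with $h(c_+)=0$. We put $\beta=h(c_-)$.

## 3. The two corners almost cancel

In this section $\alpha$ is arbitrary. Call an arc *short* if its length is below a sufficiently small constant. That constant and all upper bounds here are locally uniform in $(a,b)$.

If $u,w$ have first coordinates $x,x'$, then
$$[Tu,Tw]=[u,w]+F(x)x'-xF(x').$$
So if $u,w$ lie on the end rays of a short arc $J$, then
$$\log\frac{[Tu,Tw]}{[u,w]}=\chi^+(J)+\chi^-(J). \tag{3}$$
Here $\chi^\pm(J)=0$ unless $c_\pm\in\operatorname{int}J$. In that case, if $t,t'$ are the tangents of the distances from $c_\pm$ to the ends of $J$,
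$$\chi^\pm(J)=\log\Big(1\mp(a-b)\frac{tt'}{t+t'}\Big),\qquad|\chi^\pm(J)|\asymp\operatorname{dist}(c_\pm,\partial J). \tag{4}$$

The next lemma is a quantitative form of the commutation identity in [LR2, Theorem 3.3].

**Lemma 1.** *Let $k\ge1$. Let $K$ be a short closed arc, possibly a point, with ends $c_+$ and $f^{-k}c_-$, such that $f^kK$ is short. Let $J,fJ,\dots,f^kJ$ be short arcs with disjoint interiors, and put $\Phi(J)=\chi^+(J)+\chi^-(f^kJ)$.*

*(i) $|f^kK|\asymp|K|$ and $|\Phi(J)|\le C|K|$.*

*(ii) The involution $\tau=\sigma T^k$ maps $K$ onto itself. If $K\subset\operatorname{int}J$, and $u,w$ are the ends of $J$ in counterclockwise order, then*
$$|\Phi(J)|\asymp|K|\,\frac{\operatorname{dist}(\tau u,w)}{|J|}.$$

*Proof.* The arcs $f^kK$ and $\sigma K$ have the same ends and small length, so they coincide. Hence $|f^kK|\asymp|K|$ and $\tau K=K$.

If $K$ misses $\operatorname{int}J$, then $\Phi(J)=0$. If $K$ contains an end of $J$, both terms of $\Phi(J)$ are $O(|K|)$ by (4). So assume $K\subset\operatorname{int}J$, and take $u,w$ to be unit vectors.

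The map $\tau$ fixes a ray of $K$. Being a homogeneous involution, it fixes the vectors $v_0$ on that ray, so $T^kv_0=\sigma v_0$. By bounded distortion, $|T^kv|\asymp|v|$ over $J$. Hence $\tau$ has bounded derivative on $J$, and $\operatorname{dist}(\tau u,w)\le C|J|$.

The arcs $fJ,\dots,f^{k-1}J$ avoid $c_\pm$. So over $fJ$ the map $T^{k-1}$ is a matrix $L\in SL_2(\mathbb R)$. Since $T\tau T^{-1}=RT^{k-1}$, the matrix $RL$ fixes $Tv_0$. Its determinant is $-1$, so its trace $L_{12}+L_{21}$ is zero. With $A_z=\begin{pmatrix}z&-1\\1&0\end{pmatrix}$, multiplication gives
$$A_bLA_a-A_aLA_b=(a-b)\begin{pmatrix}-L_{12}-L_{21}&L_{11}\\L_{11}&0\end{pmatrix}=(a-b)L_{11}R.$$
Now $T^{k+1}u=A_bLA_au$ and $T^{k+1}w=A_aLA_bw$. Since $RT^{k+1}=\tau$, we get the exact formula
$$[T^{k+1}u,T^{k+1}w]=[u,w]+(a-b)L_{11}[\tau u,w].$$
By (3), the left side is $e^{\Phi(J)}[u,w]$. Also $-L_{11}$ is the first coordinate of $T^k(0,1)$, so $|L_{11}|\asymp|f^kK|\asymp|K|$. Both assertions follow. ∎

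## 4. Approximate invariants

In §§4–5, $\alpha$ is irrational. Define
$$Q_n(v)=|[v,T^{q_n}v]|,\qquad Q_n(\theta)=Q_n(e_\theta),\qquad \ell_n=\max_\theta Q_n(\theta).$$
The function $Q_n$ is continuous and piecewise a quadratic form. By (D1), $Q_n(\theta)\asymp|I_n(\theta)|$. Hence $\ell_n\le C\lambda^n$ and $\ell_n\le C\ell_{n-1}$. By (D0) and (D2),
$$\delta_n\le C\ell_{n-1}. \tag{5}$$

Put $\varphi_n^\pm(\theta)=\chi^\pm(I_n(\theta))$ and $\varphi_n=\varphi_n^++\varphi_n^-$. Write $S_N\varphi=\sum_{0\le j<N}\varphi\circ f^j$. For $v$ on the ray $\theta$, (3), (4) and (D0) give
$$\log\frac{Q_n(Tv)}{Q_n(v)}=\varphi_n(\theta),\qquad|S_N\varphi^\pm_n|\le C\ell_n\quad(N\le q_{n+1}). \tag{6}$$
The function $g_n=\log(Q_n/Q_{n-1})$ depends only on the ray, and
$$g_n\circ f^N-g_n=S_N\varphi_n-S_N\varphi_{n-1}. \tag{7}$$
In particular,
$$|g_n\circ f^N-g_n|\le C\ell_{n-1}\qquad(0\le N\le q_n). \tag{8}$$

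**Lemma 2.** *Outside a finite set of angles, $|g_n'|\le C\ell_{n-1}/Q_n$ and $|Q_n'|\le Cn\lambda^n$.*

*Proof.* Put $G=T^{q_n}$, $P=T^{q_{n-1}}$, $\ell=\ell_{n-1}$ and $v=e_\theta$. Assume that $T^jv$ is off the vertical axis for $0\le j<q_n$. Let $M=DG(v)$ and $N=DP(v)$. Then
$$g_n'(\theta)=\frac{[v,(MN-NM)v]}{[v,Mv]\,[v,Nv]}. \tag{9}$$
To check this, rotate coordinates so that $v=(1,0)$. Then $[v,Mv]=M_{21}$, its angular derivative is $M_{22}-M_{11}$, and likewise for $N$.

Let $z,w$ be vectors of comparable length making an angle $O(\ell)$, with $z$ not vertical. Then $DT(z)w=Tw$ unless the vertical axis strictly separates $z$ and $w$. If it does, the difference is a horizontal vector of length $O(\ell|w|)$. In that case the acute sector between $Tz$ and $Tw$ contains a horizontal ray, so
$$DT(z)w=(1+O(\ell))\,Tw+O(\ell)\,Tz.$$
Also $DT(z)z=Tz$.

Apply this to the pairs $(T^jv,T^jPv)$ for $0\le j<q_n$, and to the pairs $(T^jv,T^jGv)$ for $0\le j<q_{n-1}$. Their lengths are comparable by (D1). By (D0), each sequence has at most two separated pairs. Therefore
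$$MNv=(1+O(\ell))GPv+O(\ell)Gv,\qquad NMv=(1+O(\ell))PGv+O(\ell)Pv.$$
We have $GP=PG$. The brackets of $v$ with $Gv$, $Pv$ and $GPv$ are all $O(Q_{n-1}(\theta))$; for the last, note that the ray of $GPv$ lies in $I_{n-1}(\theta)$. So (9) gives the first bound.

Summing over levels and using (D3),
$$|Q_n'|\le CQ_n+C\sum_{j\le n}\ell_{j-1}\frac{Q_n}{Q_j}\le Cn\lambda^n.\qquad∎$$

Write $\operatorname{osc}$ for maximum minus minimum on the unit circle.

**Lemma 3.** $\operatorname{osc}g_n\le C(r_n\delta_n+\ell_{n-1})$.

*Proof.* Let $k$ attain $\delta_n$. By (D0), the arc between $f^kc_+$ and $c_-$ has measure at most $2\Delta_{n-1}$, so all its iterates are short. By the symmetries of §2 we may assume $k>0$. Lemma 1(i) shows that
$$\Phi=\varphi_{n-1}^++\varphi_{n-1}^-\circ f^k$$
satisfies $|\Phi|\le C\delta_n$. By (D0), $\Phi$ is nonzero at most twice along $q_n$ consecutive iterates. By (6), $S_N\Phi-S_N\varphi_{n-1}=O(\ell_{n-1})$ for every $N$. So (7) gives
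$$|g_n\circ f^N-g_n|\le C(r_n\delta_n+\ell_{n-1})\qquad(0\le N\le q_{n+1}).$$
Given $\theta$ and $\theta'$, some such $f^N\theta$ lies within measure $2\Delta_n$ of $\theta'$. By Lemma 2 and (D2), $|g_n(f^N\theta)-g_n(\theta')|\le C\ell_{n-1}$. ∎

**Lemma 4.** *Suppose $T$ has an invariant circle. For each large $n$ there is $N\le q_{n+1}$ such that $|S_N\varphi_{n-1}|\ge c\,r_n\delta_n$ on a set of measure at least $c$.*

*Proof.* Write $q=q_n$, $\Delta=\Delta_{n-1}$, $\varphi=\varphi_{n-1}$ and $J=I_{n-1}(\theta)$. Let
$$d=d_n=\min_{|k|\le q/2}\|k\alpha-\beta\|\asymp\delta_n.$$
By (D0), $d\le(\Delta+\Delta_n)/2$. We may assume $d>0$.

*Case 1: $d>0.8\Delta$.* Then $\Delta_n>0.6\Delta$, so $r_n=O(1)$. Let $U$ be the arc of those $\theta$ for which $c_+$ lies in $J$ at measure at least $0.4\Delta$ from both ends. Then $m(U)=0.2\Delta$.

For $\theta\in U$, the arc $J$ contains no $f^{-j}c_-$ with $|j|\le q/2$. So among the values $\varphi(f^j\theta)$ with $|j|\le q/2$, only $\varphi(\theta)$ is nonzero, and $|\varphi(\theta)|\asymp\Delta$. Take $N=\lfloor q/2\rfloor$ and the disjoint union $\bigcup_{0\le i<N}f^{-i}U$.

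*Case 2: $d\le0.8\Delta$.* Let $k$ attain $d$; by symmetry assume $k>0$. The arc $K$ of Lemma 1 has measure $d$. Let $U$ be the arc of those $\theta$ for which $K\subset\operatorname{int}J$ and the part of $J$ from its first end $u$ to $K$ has measure $s\in(0,\Delta/20)$.

The involution $\tau$ preserves $m$ and $K$ and reverses orientation. So the arc from $\tau u$ to the other end $w$ has measure $\Delta-d-2s\ge\Delta/10$. By Lemma 1(ii), $|\Phi(J)|\asymp d$ on $U$. By continuity, $\Phi(J)$ has constant sign there.

For $\theta\in U$ and $0\le i<q/2$, (D0) shows that $S_q\varphi(f^{-i}\theta)=\Phi(J)$. Put $M=1+\lfloor\Delta/(40\Delta_n)\rfloor$. Then $M\asymp r_n$ and $Mq\le q_{n+1}$. Since $f^q$ shifts points by measure $\Delta_n$, there is an arc $U'$ of measure $\Delta/40$ with $f^{jq}U'\subset U$ for $0\le j<M$. Thus $|S_{Mq}\varphi|\ge cMd$ on the disjoint union $\bigcup_{0\le i<q/2}f^{-i}U'$. ∎

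## 5. Proofs of Theorems 1, 2 and 3(a)

**Proof of Theorem 1.** Suppose (1) holds. By Lemma 3, $\sum\operatorname{osc}g_n<\infty$. So $\log(Q_n/Q_n(0,1))$ converges uniformly on the unit circle. The limit $H$ of $Q_n/Q_n(0,1)$ is continuous, homogeneous of degree two, and positive away from $0$. By (6), $H\circ T=H$. Hence $\{H=1\}$ is an invariant circle, and it is the asserted limit.

Conversely, suppose there is an invariant circle. We show that the oscillations of the $g_n$ add up, as in Sidon's theorem on lacunary series.

Let $\theta$ maximize $Q_{n-1}$ and let $\zeta$ maximize $g_n$. Choose $0\le j<q_n$ with $f^j\zeta$ within measure $2\Delta_{n-1}$ of $\theta$. By (8), $g_n(f^j\zeta)\ge\max g_n-C\ell_{n-1}$. By Lemma 2 and (D2), $\log Q_{n-1}(f^j\zeta)\ge\max\log Q_{n-1}-Cn\lambda^n$. The same argument applies to minima, so
$$\operatorname{osc}\log Q_n\ge\operatorname{osc}\log Q_{n-1}+\operatorname{osc}g_n-Cn\lambda^n.$$
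Since measure and length are comparable, $Q_n(\theta)\asymp\Delta_n$, and the left side is bounded. Hence $\sum\operatorname{osc}g_n<\infty$. By Lemma 4, (6) and (7), $\operatorname{osc}g_n\ge c\,r_n\delta_n-C\ell_n$. This gives (1). ∎

**Proof of Theorem 2.** By (2), the set where $\rho$ is differentiable is invariant up to a countable set. By ergodicity it has measure $0$ or $1$. Suppose it has measure $1$. Put
$$E_n(\theta)=\log\big(Q_n(\rho(\theta)e_\theta)/\Delta_n\big).$$
By (6), $S_N\varphi_n=E_n\circ f^N-E_n$.

Let $\rho$ be differentiable at $\theta$, and let $I_n(\theta)$ have ends $\theta$ and $\theta+t$. The two quantities
$$Q_n(\rho(\theta)e_\theta)=\rho(\theta)\rho(\theta+t)|\sin t|\qquad\text{and}\qquad\Delta_n=\Big|\int_\theta^{\theta+t}\rho^2\Big|$$
both equal $|t|\big(\rho(\theta)^2+\rho(\theta)\rho'(\theta)t+o(t)\big)$. Hence $E_n/\Delta_n\to0$ almost everywhere, and so in measure.

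Since $f$ preserves $m$, Lemma 4 now gives $r_n\delta_n=o(\Delta_{n-1})$, that is, $d_n=o(\Delta_n)$. Let $k_n$ attain $d_n$. For large $n$,
$$\|(k_{n+1}-k_n)\alpha\|\le2d_n<\Delta_n,\qquad|k_{n+1}-k_n|<q_{n+1}.$$
This forces $k_{n+1}=k_n$. So $\beta\equiv k\alpha \pmod 1$ for some $k$, and the parameter is critical, a contradiction.

Finally, a rectifiable arc would make $\rho$ of bounded variation on an interval, hence differentiable almost everywhere there. ∎

**Proof of Theorem 3(a).** We use a bootstrap in the spirit of [KT]. Put $\psi_n=Q_n/Q_{n-1}$. It is bounded, and Lemma 2 gives $|\psi_n'|\le C\ell_{n-1}/Q_{n-1}$. Together with (8), (D0) and (D2), this gives $\operatorname{osc}\psi_n\le C\ell_{n-1}$.

Let $Z_n=\int d\theta/Q_n$. By (D2), each arc of measure $\Delta_n$ contributes $\asymp1$, so $Z_n\asymp q_{n+1}$. Since $Z_{n-1}\ge Z_n\min\psi_n$, we obtain
$$\ell_n\le\ell_{n-1}\big(Z_{n-1}/Z_n+C\ell_{n-1}\big). \tag{10}$$

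By hypothesis there are $\gamma>1$ and $\eta>0$ with $\gamma<2-2\eta$ and $q_{n+1}\le q_n^\gamma$ for large $n$. Call $n$ *good* if $r_n\ell_{n-1}\le\ell_{n-1}^\eta$, and *bad* otherwise. By (5) and Theorem 1, it suffices to show that only finitely many $n$ are bad. From (10),
$$\ell_nZ_n\le\ell_{n-1}Z_{n-1}(1+C\ell_{n-1}^\eta)\quad(n\text{ good}),\qquad\ell_n\le C\ell_{n-1}^{2-\eta}\quad(n\text{ bad}).$$
The product of the factors $1+C\ell_{n-1}^\eta$ converges. So for large consecutive bad indices $n<n'$,
$$\ell_{n'-1}q_{n'}\le C\ell_nq_{n+1}\le\ell_{n-1}^{2-2\eta}q_{n+1}.$$
Suppose $\ell_{n-1}\le q_n^{-s}$ with $0<s\le1$, and put $s'=\min\{1,\,s(2-2\eta)/\gamma\}$. Then
$$\ell_{n'-1}\le q_{n+1}^{1-s'}/q_{n'}\le q_{n'}^{-s'}.$$

If there were infinitely many bad indices, we could start at a large one with some $s>0$ and reach $s=1$ in finitely many steps. A later bad index would then satisfy $q_n^{\gamma-1}\ge r_n>q_n^{1-\eta}$, which is false. ∎

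## 6. Varying the parameter

Fix $\mu\ne0$. We use the following facts from [LR1, Theorem 2.2] and [LR3, Theorems 2.1 and 3.2].

* The function $\alpha(\nu)$ is continuous and nonincreasing, with range $[0,1/2]$. It takes each irrational value once.
* $\Sigma_\mu$ is the complement of the union of the interiors of its level sets.
* If a rational level set is a single point, then $T$ has finite order there.

It follows that $\Sigma_\mu$ is compact and perfect, and that parameters with $\alpha$ of bounded type are dense in it. The set $\Sigma^*$ where $\alpha$ is irrational has countable complement in $\Sigma_\mu$, and $\alpha$ maps it homeomorphically onto $(0,1/2)\setminus\mathbb Q$.

We also write $f=f_\nu$ for the lift with translation number $2\pi\alpha(\nu)$. If $x_i$ is the first coordinate of $T^ie_\theta$, the chain rule gives
$$\partial_\nu f^j(\theta)=-|T^je_\theta|^{-2}\sum_{i=0}^{j-1}x_i^2. \tag{11}$$
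This is negative for $j\ge2$. The rays $fc_\pm$ are horizontal, so $f^kc_+=c_-$ requires $|k|\ge2$. Hence only countably many $\nu$ are critical.

The next lemma is a classical averaging argument; compare [Br] and [H77].

**Lemma 5.** *Suppose that at $\nu_0$ the rotation number $\alpha_0$ is irrational and there is an invariant circle, with conjugacy $h$. There is $X<0$ with the following property. For each $\varepsilon>0$, all sufficiently small $t$, all $\theta$ and all $j\in\mathbb Z$,*
$$|h(f^j_{\nu_0+t}\theta)-h(\theta)-j(\alpha_0+Xt)|\le(\varepsilon|j|+C_\varepsilon)|t|.$$
*In particular $\alpha'(\nu_0)=X$.*

*Proof.* By (11), uniformly in $s$,
$$hf_{\nu_0+t}h^{-1}(s)=s+\alpha_0+t\xi(s)+o(t),$$
where $\xi$ is continuous with mean $X<0$. Choose $N$ so that all Birkhoff averages of $\xi$ of length $N$ under rotation by $\alpha_0$ lie within $\varepsilon/2$ of $X$. For small $t$, the $N$th iterate differs from translation by $N(\alpha_0+Xt)$ by at most $\varepsilon N|t|$. For $j>0$, split $j$ into blocks of length $N$ and a remainder. The case $j<0$ follows by inversion. ∎

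**Proof of Theorem 4(a).** For the measure we follow Herman's argument [H77]. Let $A\subset\Sigma^*$ be the set where $\alpha$ has exponent less than $3$. By Theorem 3(a) and Lemma 5, $\alpha$ has a finite derivative at every point of $A$. Hence $1/2=|\alpha(A)|\le\int_A|\alpha'|$, and $|A|>0$.

To see that $\Sigma_\mu$ has empty interior, it suffices to prove the following: *if $p'q-pq'=1$, then $T$ cannot have finite order at two parameters $\nu,\nu'$ with rotation numbers $p/q$ and $p'/q'$.* Indeed, every interval contains such a pair of fractions, and one of their level sets then has interior.

Suppose $T$ has finite order at both. A finite-order parameter is critical: otherwise $\log Df^q$ would have a corner at $c_+$, although $f^q$ is the identity on rays. So for a suitable lift of $c_-$ and some $2\le k\le q-2$,
$$f_\nu^{k-q}(c_+)+2\pi p=c_-=f_\nu^k(c_+).$$
Since $\nu'<\nu$, (11) gives
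$$f_{\nu'}^{k-q}(c_+)+2\pi p<c_-<f_{\nu'}^k(c_+).$$
Because $p'q-pq'=1$, the two outer points are consecutive in the lifted $f_{\nu'}$-orbit of $c_+$. So $\nu'$ is not critical, a contradiction. ∎

**Proof of Theorem 4(b).** (For smooth families, compare [Ts].) In this proof constants depend only on $\mu$. For a reduced fraction $p/q$ with $q$ large, let
$$B=\{\nu\in\Sigma^*:0<\alpha(\nu)-p/q<q^{-5/2}\}.$$
We show that $|B|\le Cq^{-5/2}$.

On the half-line where $\alpha(\nu)>p/q$, put
$$D(\theta)=f^q_\nu(\theta)-\theta-2\pi p>0,\qquad W=-\partial_\nu D>0,\qquad Y(\nu)=\int\frac{d\theta}{D}.$$
The function $Y$ is $C^1$ and increasing. For $\nu\in B$, the fraction $p/q$ is a convergent of $\alpha$. So (D2) gives $1/Y\asymp q\alpha-p\le q^{-3/2}$. By (11) and (D1),
$$W\ge c\sum_{j=1}^{q-1}\frac1{Df^j}\ge\frac{c\,(q-1)^2}{\sum_{j=1}^{q-1}Df^j},$$
so $\int d\theta/W\le C/q$. By Cauchy–Schwarz,
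$$Y^2\le\int\frac{W}{D^2}\,d\theta\int\frac{d\theta}W\le\frac{CY'}q.$$
Thus $-(1/Y)'\ge cq$ on $B$. Since $1/Y$ is monotone, $cq|B|\le\sup_B(1/Y)\le Cq^{-3/2}$, as claimed.

The same bound holds on the other side of $p/q$. Since $\sum_q q\cdot q^{-5/2}<\infty$, the Borel–Cantelli lemma shows that $\alpha$ has exponent at most $5/2$ for almost every $\nu\in\Sigma_\mu$. Discard the countably many critical parameters and apply Theorems 3(a) and 2. ∎

**Proof of Theorems 3(b) and 4(c).** Take any finite string of partial quotients whose first entry is at least $2$.

*Claim.* The string can be extended by 1s and 2s up to an arbitrarily large index $n$, and then by the single entry $\lceil q_n\log q_n\rceil$, so that $r_n\delta_n\ge1$ for every $\nu\in\Sigma^*$ whose rotation number begins with the extended string.

There are uncountably many infinite continuations by 1s and 2s. Choose one, $\alpha_0$, whose parameter $\nu_0$ is not critical. There is an invariant circle at $\nu_0$; let $h$ and $\beta$ belong to it.

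First, $\limsup\|q_n\beta\|>0$. Otherwise, since the partial quotients are bounded, the integers nearest to $q_n\beta$ would eventually satisfy the same recurrence as $p_n$ and $q_n$. They would then equal $kp_n+lq_n$ for fixed integers $k,l$. This gives $\beta=k\alpha_0+l$, making $\nu_0$ critical.

Take a large $n$ with $\|q_n\beta\|\ge c$. Let $\nu=\nu_0+t$ have a rotation number that begins with the first $n$ entries of $\alpha_0$, followed by $\lceil q_n\log q_n\rceil$. Then $\alpha(\nu)=p_n/q_n+O(q_n^{-3})$. Monotonicity and Lemma 5 give $t=O(q_n^{-2})$ and, uniformly in such $\nu$,
$$h(f_\nu^kc_+)=kp_n/q_n+o(1/q_n)\qquad(|k|\le q_n/2).$$
So at $\nu$ we have $\delta_n\ge c'/q_n$ and $r_n\delta_n\ge c'\log q_n\ge1$. This proves the claim.

Applying the claim repeatedly gives a rotation number with the prescribed initial string, with exponent exactly $3$, and for which (1) fails. This proves Theorem 3(b).

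The claim also shows that, for each $N$, the set of $\nu$ with $r_n\delta_n\ge1$ for some $n>N$ contains a dense open subset of $\Sigma^*$. So (1) fails on a residual subset of $\Sigma_\mu$. The dense orbit comes from Herman's result quoted in §1. ∎

## 7. Density of finite-order maps

A critical parameter with rational rotation number need not have finite order [LR2, Example 4.3]. The next lemma gives a condition under which it does.

**Lemma 6.** *Fix $B\ge1$ and a parameter with irrational rotation number. At every sufficiently close parameter with $\alpha=p/q$ in lowest terms and $f^kc_+=c_-$ for some $0<k\le Bq$, the map $T$ has finite order.*

*Proof.* Take a periodic orbit of $f$, and let $\varepsilon$ be the length of its largest gap. The circle map at the fixed parameter is minimal, so $\varepsilon\to0$ as we approach that parameter.

Suppose first that $c_+$ is interior to a gap $J$. Write $k=k_0+jq$ with $0\le k_0<q$ and $0\le j\le B$. Then $c_-$ is interior to the gap $f^{k_0}J$, and $k_0\neq0$ because $J$ is short. Let $K\subset J$ be the arc joining $c_+$ to $f^{-k_0}c_-=f^{jq}c_+$, and put $\delta=|K|$. By (3) and Lemma 1(i), applied to subarcs of $J$,
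$$[T^qu,T^qw]=(1+O(\delta))[u,w]\qquad\text{for all }u,w\text{ over }J. \tag{12}$$

The unit vectors $z,z'$ at the ends of $J$ lie on one periodic orbit of rays. So $T^q$ multiplies both by the same positive number, which is $1+O(\delta)$ by (12). Taking brackets with $z$ and $z'$ in (12) gives, for $s,s'\ge0$,
$$T^q(sz+s'z')=(1+O(\delta))\,sz+(1+O(\delta))\,s'z'.$$
So $f^q$ moves points of $J$ by $O(\delta\varepsilon)$. Hence $\delta\le CB\varepsilon\delta$, which forces $\delta=0$ for small $\varepsilon$. Then $T^q$ is the identity over $J$, and therefore everywhere.

If instead $c_+$ is on the periodic orbit, then so is $c_-$. In that case (12) holds on any gap with $\delta=0$, and the same conclusion follows. ∎

**Lemma 7.** *For a given irrational $\alpha$ and a given $k\ge1$, only countably many $(a,b)$ have rotation number $\alpha$ and satisfy $f^kc_+=c_-$.*

*Proof.* We pass to a Hill equation, a form of Herman's Schwarzian derivative method. By the theorem of Lagarias and Rains, there is an invariant circle with $\rho$ piecewise smooth. Parametrize it as $\Gamma(s)=(x(s),y(s))$, where $s=h(\theta)\in\mathbb R/\mathbb Z$. Then $[\Gamma,\Gamma']=1$, so $\Gamma''=-V\Gamma$ for a finite signed measure $V$.

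From $\Gamma(s+\alpha)=T\Gamma(s)$ we get $y(s+\alpha)=x(s)$ and
$$x(s+\alpha)+x(s-\alpha)=F(x(s)). \tag{13}$$
Hence both $x''=-Vx$ and $x''=-V(\cdot+\alpha)x$. The function $x$ vanishes only at $0$ and $k\alpha$. So $V(\cdot+\alpha)-V$ is supported on these two points, and it has total mass zero.

Let $\Pi$ be the sum of the unit masses at $\alpha,2\alpha,\dots,k\alpha$. Then $\Pi(\cdot+\alpha)-\Pi$ is the unit mass at $0$ minus the unit mass at $k\alpha$. So $V-\kappa\Pi$ is rotation invariant for some real $\kappa$, and $V=\kappa\Pi+E\,ds$ with $E$ constant. Thus $E$ is a double eigenvalue, with eigenfunctions $x$ and $y$, of
$$\mathcal H_\kappa=-\frac{d^2}{ds^2}-\kappa\Pi\qquad\text{on }\mathbb R/\mathbb Z.$$
The pair $(\kappa,E)$ determines $x$ up to a positive factor, because $x(0)=0$ and $x<0$ just to the right of $0$. By (13), it determines $(a,b)$.

It remains to count the pairs $(\kappa,E)$. The operators $\mathcal H_\kappa$ are defined by the forms $\int|u'|^2-\kappa\sum_{j=1}^k|u(j\alpha)|^2$ on $H^1(\mathbb R/\mathbb Z)$. They form a self-adjoint holomorphic family of type (B) with compact resolvent. By the Rellich–Kato theorem [K, VII, Theorem 3.9 and Remark 4.22], their eigenvalues, counted with multiplicity, are given by real-analytic functions $E_i(\kappa)$ on $\mathbb R$.

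At $\kappa=0$ the multiple eigenvalues are $4\pi^2l^2$ for $l\ge1$, with eigenfunctions $e^{\pm2\pi ils}$. By first-order perturbation theory, the two branches through $4\pi^2l^2$ have slopes
$$-k\pm\Big|\sum_{j=1}^ke^{4\pi ilj\alpha}\Big|.$$
These differ because $\alpha$ is irrational. So the $E_i$ are pairwise distinct analytic functions, and they have only countably many crossings. ∎

**Proof of Theorem 5.** By §6, it suffices to approximate a parameter $(\mu,\nu_0)$ with $\mu\ne0$ and rotation number $\alpha_0$ of bounded type. Let $h$ and $X$ be as in Lemma 5.

For large $n$, use (D0) to choose $k\in[q_n,2q_n)$ and a lift of $c_-$ with $|k\alpha_0-h(c_-)|\le2/q_n$. By Lemma 5, the quantity $h(f^k_{\nu_0+t}c_+)-h(c_-)$ has opposite signs at $t=\pm3/(|X|q_n^2)$. So $f^kc_+=c_-$ at some $\nu_n=\nu_0+O(q_n^{-2})$, and $\alpha(\nu_n)=\alpha_0+O(q_n^{-2})$. We show that $(\mu,\nu_n)$ lies in the closure of $\Omega_P$ for all large $n$.

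Suppose $\alpha(\nu_n)=p/q$ is rational. Since $\alpha_0$ has bounded type, $q\ge cq_n$. So $k\le Bq$ with $B$ independent of $n$, and Lemma 6 gives $(\mu,\nu_n)\in\Omega_P$.

Suppose $\alpha(\nu_n)$ is irrational. By (11), the equation $f^kc_+=c_-$ defines a continuous curve through $(\mu,\nu_n)$, which is locally a graph over the $\mu$-axis. By Lemma 7, $\alpha$ is not constant on any subarc through this point. So arbitrarily near the point, $\alpha$ takes rational values on the curve with denominators greater than $k$. Lemma 6, applied at $(\mu,\nu_n)$ with $B=1$, puts these parameters in $\Omega_P$.

Since $\nu_n\to\nu_0$, the theorem follows. ∎

## References

[BBR] A. F. Beardon, S. R. Bullett, P. J. Rippon, *Periodic orbits of difference equations*, Proc. Roy. Soc. Edinburgh 125A (1995), 657–674.

[Br] P. Brunovský, *Generic properties of the rotation number of one-parameter diffeomorphisms of the circle*, Czechoslovak Math. J. 24 (1974).

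[GH] W. H. Gottschalk, G. A. Hedlund, *Topological Dynamics*, Amer. Math. Soc., 1955.

[H77] M. Herman, *Mesure de Lebesgue et nombre de rotation*, Lecture Notes in Math. 597 (1977).

[H79] M. Herman, *Sur la conjugaison différentiable des difféomorphismes du cercle à des rotations*, Publ. Math. IHÉS 49 (1979).

[H86] M. Herman, *Sur les courbes invariantes par les difféomorphismes de l'anneau*, Vol. 2, Astérisque 144 (1986). Cited as reported in [LR1]–[LR3].

[HS] J. Hawkins, K. Schmidt, *On $C^2$-diffeomorphisms of the circle which are of type III$_1$*, Invent. Math. 66 (1982).

[K] T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed., Springer, 1976.

[KT] K. Khanin, A. Teplinsky, *Herman's theory revisited*, Invent. Math. 178 (2009); arXiv:0707.0075.

[LR1], [LR2], [LR3] J. C. Lagarias, E. Rains, *Dynamics of a family of piecewise-linear area-preserving plane maps*. I: *Rational rotation numbers*, arXiv:math/0301294. II: *Invariant circles*, arXiv:math/0303007. III: *Cantor set spectra*, arXiv:math/0505103.

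[LW] J. Li, L. Wang, *On $C^2$ circle diffeomorphisms with rotation numbers of constant type*, arXiv:2610.30750.

[RSV] J. A. G. Roberts, A. Saito, F. Vivaldi, *Critical curves of a piecewise linear map*, arXiv:2104.07197.

[Ts] M. Tsujii, *Rotation number and one-parameter families of circle diffeomorphisms*, Ergodic Theory Dynam. Systems 12 (1992).
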